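\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\HC}{\mathcal{H}}
\DeclareMathOperator{\Rat}{Rat}

\title[Infinitely renormalizable maps on a hyperbolic boundary]{Infinitely renormalizable maps on the boundary of a hyperbolic component}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a hyperbolic component $\HC$ of rational maps with connected Julia sets whose boundary contains infinitely renormalizable maps.
In fact, every real polynomial $z^4+c$ with connected Julia set and only repelling cycles is hybrid equivalent to a polynomial-like restriction of a map on $\partial\HC$.
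Thus the finite renormalizability of boundary maps, which holds for all bounded hyperbolic components of polynomials, fails for rational maps.
We also show that $\HC$ self-bumps at the maps we construct, although they have no indifferent cycles.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}
Let $\Rat_d$ be the space of rational maps of degree $d\geq 2$.
The maps whose critical orbits all tend to attracting cycles are called {\em hyperbolic}, and the connected components of this open set are the {\em hyperbolic components}.
When its Julia sets are connected, a hyperbolic component is modeled on a space of Blaschke products \cite{Mil12}.
The basic question about its boundary is which dynamical systems can arise when these Blaschke products degenerate.

For polynomials, the answer is restrictive.
Luo \cite{Luo1} showed that the geometrically finite maps on the boundary of the main hyperbolic component are built from simplicial Hubbard trees in finitely many steps.
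N.~Gao and Peng \cite{GP} recently proved that every map on the boundary of any bounded hyperbolic component of polynomials is at most finitely renormalizable.
In this paper we show that rational maps behave differently.
\begin{itemize}
\item We give an explicit hyperbolic component $\HC$, with connected Julia sets, whose boundary realizes every non-periodic unimodal kneading sequence.
In particular, $\partial\HC$ contains infinitely renormalizable maps of every real combinatorial type.
\item We show that each of these maps is approached from $\HC$ in two locally disconnected ways.
\end{itemize}

The results have the following place in Sullivan's dictionary.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|p{0.45\textwidth}|p{0.45\textwidth}|}
\hline
\textbf{Complex dynamics} & \textbf{Kleinian groups}\\ \hline\hline
Hyperbolic component with connected Julia sets & Deformation space of a manifold with incompressible boundary\\ \hline
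Infinitely renormalizable map & Doubly degenerate group\\ \hline
Such maps lie on $\partial\HC$ & Such groups are limits of quasi-Fuchsian groups\\ \hline
Self-bumps without parabolic cycles & No self-bumps without accidental parabolics\\ \hline
\end{tabular}
\end{center}

\subsection*{Renormalization on the boundary}
We use the theory of polynomial-like maps \cite{DH85}.
A rational map $g$ is {\em infinitely renormalizable} if iterates of $g$ have polynomial-like restrictions with connected filled Julia sets $K_1, K_2,\ldots$, all containing the same critical point, such that the period of $K_n$ under $g$ tends to infinity.

Such maps certainly occur on the boundary of hyperbolic components with disconnected Julia sets, the complement of the Mandelbrot set being the first example.
The question concerns connected Julia sets.
For polynomials, this is the case of bounded components, where \cite[Theorem 1.4]{GP} rules them out.
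That theorem is what makes puzzle techniques available on the boundary, and it yields local connectivity and rigidity for boundary maps without irrationally indifferent cycles \cite[Corollaries 1.2 and 1.3]{GP}.

Consider the rational map of degree $12$
\begin{equation}\label{eqn:center}
f_*(z)=\frac{w^3(2-w)}{w+\frac14}, \qquad\text{where } w=2-\frac{243}{16}\,z^2(1-z).
\end{equation}
Its critical values are $0$, $1$ and $\infty$.
The points $0$ and $\infty$ are superattracting fixed points, and $f_*(1)=0$.
So $f_*$ is hyperbolic and post-critically finite.
Let $\HC\subseteq\Rat_{12}$ be the hyperbolic component containing $f_*$.
Every map in $\HC$ has connected Julia set, since $f_*$ does.

\begin{theorem}\label{thm:main}
Let $c\in\R$, and suppose that $P_c(z)=z^4+c$ has connected Julia set and that all its cycles in $\C$ are repelling.
Then there is a real map $g\in\partial\HC$ with a polynomial-like restriction hybrid equivalent to $P_c$.
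The map $g$ has two superattracting fixed points, and all its other cycles are repelling.
\end{theorem}

\begin{cor}\label{cor:inf}
The boundary $\partial\HC$ contains infinitely renormalizable maps.
Every infinite sequence of unimodal renormalization types occurs, including the period doubling sequence and sequences with unbounded periods.
\end{cor}

Thus a description of the boundaries of hyperbolic components of rational maps must include the renormalization theory of interval maps, even for maps without indifferent cycles.

\subsection*{The construction}
The maps $g$ belong to an explicit real family, and they restrict to unimodal maps of $[0,1]$.
When the critical value $v$ of this restriction is strictly pre-periodic, two conjugate rays in the immediate basin of $\infty$ land at $v$, one from each side of the real line.

The turning point has local degree $4$, so under perturbation $v$ splits into two critical values.
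We push one out along the upper ray and the other along the lower ray.
Usually, pushing critical values into a basin makes it multiply connected.
Here the preimages of the basin that are adjacent to the non-real directions at the turning point are dead ends, and one choice of the splitting joins these components without creating a loop.
A quasiconformal stretching then carries the perturbed map to $f_*$.
Since the same center $f_*$ is reached from every such $g$, we can pass to limits.

The proof in \cite{GP} separates two points of a critical orbit by a pair of external rays, although for nearby hyperbolic maps these points lie in one bounded Fatou component.
Separating ray pairs exist in our example too.
They give no contradiction, because they lie in the Fatou component that contains the critical values.

\subsection*{Self-bumps on $\partial\HC$}
The construction is not symmetric under complex conjugation, while its limits are.
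This gives the following.

\begin{theorem}\label{thm:sb}
The map $g$ in Theorem \ref{thm:main} can be chosen so that $N\cap\HC$ is disconnected for every sufficiently small neighborhood $N$ of $g$ in $\Rat_{12}$.
\end{theorem}

\subsection*{Comparisons with Kleinian groups}
\begin{itemize}
\item {\em Double limits:} Infinitely renormalizable maps are the counterparts of doubly degenerate surface groups \cite{McM96}.
Thurston \cite{Th} obtains these groups by degenerating both sides of a quasi-Fuchsian group at once.
In our construction, two critical values approach an invariant interval from its two sides.
Luo's double limit theorem \cite{Luo2} is different in nature, as it concerns geometrically finite limits.
\item {\em Self-bumps:} For a $3$-manifold with incompressible boundary, there is no self-bumping at a group without accidental parabolics \cite{BBCM}.
The self-bumps in \cite{Luo1} also occur at parabolic maps.
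Theorem \ref{thm:sb} gives self-bumps at the analogues of doubly degenerate groups, where the Kleinian theory has none.
\end{itemize}

\subsection*{Notes and references}
Local connectivity and rigidity on the regular boundary of the main hyperbolic component were proved in \cite{CWY}, and the density of cusps in \cite{GPW}.
For other polynomial components see \cite{GWW}, and for boundaries in families of rational maps see \cite{QRWY, RWY}.
We know of no earlier example of an infinitely renormalizable map on the boundary of a hyperbolic component with connected Julia sets.

Stretching is due to Branner and Hubbard \cite{BH}.
Perturbing a pre-periodic critical value along a ray goes back to Douady and Hubbard.
Exhibiting a self-bump by two complex conjugate approaches follows \cite{Luo1}.

Our results concern one component, and they do not classify its boundary.
We do not decide whether $12$ is the least possible degree, or whether the same phenomenon occurs when all Fatou components are Jordan domains.
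Nor do we decide whether, for rational maps, all boundary maps without indifferent cycles have locally connected Julia sets.

\subsection*{Outline of the paper}
In \S\ref{sec:family} we introduce a two-parameter family containing $f_*$ and study its real slice.
A criterion for a map of the family to lie in $\HC$ is proved in \S\ref{sec:stretch}.
In \S\ref{sec:mis} we use it to place the real Misiurewicz maps on $\partial\HC$.
Theorem \ref{thm:main} and Corollary \ref{cor:inf} are proved in \S\ref{sec:boundary}, and Theorem \ref{thm:sb} in \S\ref{sec:sb}.

\section{A family of rational maps}\label{sec:family}
We write $\Hyp^+$ and $\Hyp^-$ for the open upper and lower half-planes, and we set $\omega=2/3$.

\subsection*{The two factors}
For $\gamma\in\C-\{0,-2\}$ and $b\in\C-\{2\}$, let
\begin{align*}
h_\gamma(w)&=\frac{w^3(2-w)}{r_\gamma(w)}, \qquad r_\gamma(w)=(w-\gamma)^2+2\gamma w^2,\\
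Q_b(z)&=2-\frac{27}{4}(2-b)\,z^2(1-z),
\end{align*}
and define
$$
f_{\gamma,b}=h_\gamma\circ Q_b.
$$
Since $r_\gamma(0)=\gamma^2$ and $r_\gamma(2)=(\gamma+2)^2$, the map $h_\gamma$ has degree $4$.
Hence $f_{\gamma,b}$ is a holomorphic family in $\Rat_{12}$.
A computation gives
\begin{equation}\label{eqn:h}
1-h_\gamma(w)=\frac{(w^2-w+\gamma)^2}{r_\gamma(w)},\qquad
h_\gamma'(w)=\frac{2w^2(w^2-w+\gamma)\big(3\gamma-(1+2\gamma)w\big)}{r_\gamma(w)^2}.
\end{equation}

Suppose that $\gamma\neq-1/2$.
Then $h_\gamma$ has a double pole at $\infty$.
It has two simple finite poles, as the discriminant of $r_\gamma$ is $-8\gamma^3$.
Its critical values are $0$, $1$, $\infty$ and $v(\gamma)$, where
\begin{equation}\label{eqn:v}
s=s(\gamma)=\frac{3\gamma}{1+2\gamma},\qquad v(\gamma)=h_\gamma(s)=\frac{s(3-2s)^2}{2}.
\end{equation}
The cubic polynomial $Q_b$ has critical points $0,\omega,\infty$, with values $2,b,\infty$.
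So the critical values of $f_{\gamma,b}$ are $0$, $1$, $\infty$ and
$$
v_1=v(\gamma),\qquad v_2=h_\gamma(b).
$$
We have $f_{\gamma,b}(0)=f_{\gamma,b}(1)=0$.
The points $0$ and $\infty$ are superattracting fixed points of local degrees $2$ and $6$.

For $\gamma=-1/2$, the map $h_\gamma$ has a triple pole at $\infty$ and a simple pole at $-1/4$, and its critical values are $0,1,\infty$.
The map in \eqref{eqn:center} is
$$
f_*=f_{-1/2,\,-1/4}.
$$
Its local degrees at $0$ and $\infty$ are $2$ and $9$.

Both factors are determined by their branching.

\begin{lem}\label{lem:rec}
Let $h$ be a rational map of degree $4$ with a triple zero at $0$, a simple zero at $2$ and a double pole at $\infty$.
Suppose that all zeros of $1-h$ have even order.
Then $h=h_\gamma$ for some $\gamma\neq 0,-2,-1/2$.

If $Q$ is a cubic polynomial and $Q-2$ has a double zero at $0$ and a simple zero at $1$, then $Q=Q_b$ for some $b\neq2$.
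\end{lem}
\begin{proof}
Write $h=w^3(2-w)/r(w)$ with $\deg r=2$.
The numerator $w^4-2w^3+r(w)$ of $1-h$ is the square of a monic quadratic polynomial.
Comparing coefficients of $w^3$ shows that this polynomial is $w^2-w+\gamma$ for some $\gamma$.
Hence $r=r_\gamma$.
The three values of $\gamma$ are excluded by the degree of $h$ and its order at $\infty$.
The second statement is immediate.
\end{proof}

\subsection*{The real slice}
For $\gamma\in[1/4,1]$, let
$$
g_\gamma=f_{\gamma,s(\gamma)}.
$$
As $\gamma$ goes from $1/4$ to $1$, the point $s$ increases from $1/2$ to $1$, and $v=v_1=v_2$ decreases from $1$ to $1/2$.
The polynomial $r_\gamma$ is positive on $\R$.
By \eqref{eqn:h}, $h_\gamma$ is increasing on $(-\infty,s]$ and decreasing on $[s,\infty)$.
The polynomial $Q_s$ folds $[0,1]$ onto $[s,2]$.
Therefore
$$
g_\gamma:[0,1]\longrightarrow[0,1]
$$
is unimodal, with $g_\gamma(0)=g_\gamma(1)=0$ and maximum $g_\gamma(\omega)=v$.

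For the rest of this section, fix $\gamma\in(1/4,1]$ and write $g=g_\gamma$, $h=h_\gamma$.
The critical values of $g$ and of $h$ are $0<v<1$ and $\infty$.
The only critical point of $g$ in $(0,1)$ is $\omega$, and it has local degree $4$.

We have $Q_s(z)\in[2,\infty)$ exactly when $z^2(z-1)\geq 0$.
This set of points $z=x+iy$ is the union of $[1,\infty)$ and the left branch of the hyperbola $y^2=3x^2-2x$.
Let $Y$ be the component of its complement that contains $(0,1)$.
Then
\begin{equation}\label{eqn:Y}
\overline{Y}-\{0,\infty\}\subseteq\{z:|\arg z|<2\pi/3\}.
\end{equation}
Since $h([2,\infty))=(-\infty,0]$, a connected subset of $\C$ lies in $Y$ whenever it meets $(0,1)$ and its image under $g$ avoids $(-\infty,0]$.

\begin{lem}\label{lem:pl}
The map $g$ has a polynomial-like restriction $g:D'\longrightarrow D$ of degree $4$, symmetric about $\R$, whose only critical point is $\omega$.
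If the orbit of $\omega$ does not converge to $0$, then its filled Julia set is connected.
\end{lem}
\begin{proof}
Choose $0<\epsilon<1/2$ so that $|g|\leq\epsilon/2$ on $\{|z|\leq\epsilon\}$ and $|g|\geq2/\epsilon$ on $\{|z|\geq1/\epsilon\}$.
Let
$$
D=\{z:\epsilon<|z|<1/\epsilon,\ |\arg z|<3\pi/4\}-[1,\infty).
$$
This domain is simply connected, and the only critical value it contains is $v$.
So the component $D'$ of $g^{-1}(D)$ containing $\omega$ is a disk, mapped onto $D$ with degree $4$ and branched only at $\omega$.
Note that $D'\subseteq Y$.

Let $z\in\overline{D'}$, so that $g(z)\in\overline D$.
The choice of $\epsilon$ gives $\epsilon<|z|<1/\epsilon$, and \eqref{eqn:Y} gives $|\arg z|<3\pi/4$.
Also $z\notin[1,\infty)$, since $g$ maps this ray into $(-\infty,0]$.
Thus $\overline{D'}\subseteq D$.

The set $\{x\in[0,1]:g(x)>\epsilon\}$ is an interval containing $\omega$, so it lies in $D'$.
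An orbit in $[0,1]$ which leaves it converges to $0$.
This proves the last statement.
\end{proof}

\subsection*{The sheets of $h$}
All critical values of $h$ lie on $\R\cup\{\infty\}$.
So each component of $h^{-1}(\Hyp^\pm)$ is mapped conformally onto $\Hyp^\pm$.
We call these components {\em sheets}.
A sheet is disjoint from $\R$.
The corresponding inverse branch extends continuously to the closed half-plane in $\hat\C$, and we call its value at $\infty$ the {\em pole} of the sheet.

The finite poles of $h$ are non-real and conjugate.
Let $p$ be the one in $\Hyp^-$.
Let $\eta^\pm$ be the inverse branch of $h$ on $\Hyp^\pm$ with $\eta^\pm(\infty)=p$.

\begin{lem}\label{lem:sheets}
The two sheets adjacent to $(s,\infty)$ have pole $\infty$.
Moreover, $\eta^-(v)=s$, while $\eta^+(v)$ is not a critical point of $h$.
\end{lem}
\begin{proof}
There are no critical points on $(-\infty,0)$ or $(s,\infty)$, and $\infty$ is a double pole.
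Hence the sheets with pole $\infty$ are exactly the four sheets adjacent to these two intervals.

Let $A\subseteq\Hyp^-$ be the sheet adjacent to $(0,s)$.
It is mapped onto $\Hyp^-$, since $h$ is increasing there.
So it is not adjacent to $(s,\infty)$, where $h$ is decreasing.
It is not adjacent to $(-\infty,0)$ either, since $h$ has local degree $3$ at $0$ and $A$ occupies a single sector of angle $\pi/3$ there.
Thus the pole of $A$ is $p$.
It follows that $A=\eta^-(\Hyp^-)$ and $\eta^-(v)=s$.

The four sheets meeting at $s$ are $A$, its mirror image, and the two sheets adjacent to $(s,\infty)$.
Their poles are $p,\overline p,\infty,\infty$.
The sheet $\eta^+(\Hyp^+)$ has pole $p$ and differs from $A$, so it is not among them.
Hence $\eta^+(v)\neq s$, and $s$ is the only critical point over $v$.
\end{proof}

The asymmetry between $\eta^-$ and $\eta^+$ is what will keep the Julia set connected.

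\section{Stretching to the center}\label{sec:stretch}
Let $f=f_{\gamma,b}$ with $\gamma\neq-1/2$.
Let $\Phi$ be a B\"ottcher coordinate near $\infty$, so that $\Phi\circ f=\Phi^6$.
The {\em potential} $G=\log|\Phi|$ extends by the equation $G\circ f=6G$ to the whole basin of $\infty$, with values in $(0,\infty]$.
It is harmonic away from the iterated preimages of $\infty$.

\begin{prop}\label{prop:crit}
Let $0<t<\infty$, and let $\Delta$ be the component of $\{G>t/2\}$ containing $\infty$.
Suppose that
\begin{enumerate}
\item $v_1,v_2\in\Delta$ and $G(v_1)=G(v_2)=t$;
\item $b$ and $\infty$ lie in different components of $h_\gamma^{-1}(\Delta)$.
\end{enumerate}
Then $f\in\HC$.
\end{prop}

We first note that (1) already makes $f$ hyperbolic, and that it determines the shape of $\Delta$.

\begin{lem}\label{lem:disk}
Under condition (1), $\Phi^{-1}$ extends univalently to $\{|u|>e^{t/6}\}$, and $\Delta$ is the Jordan disk $\Phi^{-1}(\{|u|>e^{t/2}\})$.
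\end{lem}
\begin{proof}
The inverse B\"ottcher map extends univalently until the boundary of its image meets a critical point \cite[Theorem 9.3]{Mil06}.
A critical point of finite potential is mapped to $v_1$ or $v_2$, so its potential is $t/6$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:crit}]
For $\tau\geq1$, consider the Beltrami coefficient
$$
\mu_\tau=\frac{\tau-1}{\tau+1}\cdot\frac{\overline\partial G}{\partial G}
$$
on the basin of $\infty$, extended by $0$.
It is invariant under $f$.
Let $\phi_\tau$ be the quasiconformal map with coefficient $\mu_\tau$ fixing $0,1,\infty$.
Let $\psi_\tau$ be the one with coefficient $h_\gamma^*\mu_\tau$ fixing $0,2,\infty$.
The maps $\phi_\tau\circ h_\gamma\circ\psi_\tau^{-1}$ and $\psi_\tau\circ Q_b\circ\phi_\tau^{-1}$ are rational.
By Lemma \ref{lem:rec}, they equal $h_{\gamma_\tau}$ and $Q_{b_\tau}$, where $b_\tau=\psi_\tau(b)$.
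Thus
$$
f_\tau:=\phi_\tau\circ f\circ\phi_\tau^{-1}=f_{\gamma_\tau,b_\tau}
$$
is a continuous path of hyperbolic maps starting at $f$.
It suffices to show that $f_\tau\to f_*$ as $\tau\to\infty$.

By Lemma \ref{lem:disk}, the annulus $\Phi^{-1}(\{e^{t/4}<|u|<e^{t/2}\})$ separates $\Delta$ from $\{0,1\}$.
In the coordinate $u$, $\mu_\tau$ is the coefficient of $u\mapsto u|u|^{\tau-1}$.
So $\phi_\tau$ multiplies the modulus of this annulus by $\tau$.
Hence the disks $\Delta_\tau=\phi_\tau(\Delta)$ shrink to the point $\infty$.

In particular, $v(\gamma_\tau)=\phi_\tau(v_1)\to\infty$.
By \eqref{eqn:v}, $s(\gamma_\tau)\to\infty$, and so $\gamma_\tau\to-1/2$.
Therefore $h_{\gamma_\tau}\to h_{-1/2}$ uniformly on $\hat\C$.
Since also $h_{\gamma_\tau}(b_\tau)=\phi_\tau(v_2)\to\infty$, every limit point of $b_\tau$ is a pole of $h_{-1/2}$.
These poles are $-1/4$ and $\infty$, and it remains to exclude $\infty$.

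Let $B=\{z\in\hat\C:|z|>2\}$.
For large $\tau$, we have $\overline{\Delta_\tau}\subseteq B$, and the critical values of $h_{\gamma_\tau}$ in $B$ all lie in $\Delta_\tau$.
So each component of $h_{\gamma_\tau}^{-1}(B)$ contains exactly one component of $h_{\gamma_\tau}^{-1}(\Delta_\tau)$.
By (2), $b_\tau$ and $\infty$ lie in different components of $h_{\gamma_\tau}^{-1}(B)$.
On the other hand, a fixed disk $W$ around $\infty$ satisfies $h_{\gamma_\tau}(W)\subseteq B$ for all large $\tau$.
Thus $b_\tau\notin W$, and $b_\tau\to-1/4$.
\end{proof}

\section{Misiurewicz maps on $\partial\HC$}\label{sec:mis}
In this section we prove the following.

\begin{prop}\label{prop:mis}
Let $\gamma_0\in(1/4,1]$, and suppose that the orbit of $\omega$ under $g_{\gamma_0}$ lands on a repelling cycle.
Then $g_{\gamma_0}\in\partial\HC$.
\end{prop}

Write $g=g_{\gamma_0}$, $v=v(\gamma_0)$ and $y_k=g^k(v)$.
The point $\omega$ is not periodic, and its orbit avoids $0$.
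So $y_k\in(0,1)-\{\omega\}$ for all $k\geq0$, and $y_k\in(0,v)$ for $k\geq1$.
In particular, no $y_k$ is a critical point.

\subsection*{Two rays landing at the critical value}
All finite critical values of $g$ lie in the invariant interval $[0,1]$, and the finite poles of $g$ are simple.
So $\infty$ is the only critical point in its basin.
Hence $\Phi$ maps the immediate basin $U$ of $\infty$ conformally onto the exterior of the unit disk.
The {\em ray of angle $\theta$} is the curve $t\mapsto\Phi^{-1}(e^{t+2\pi i\theta})$.

We have $g(z)\sim-Cz^6$ at $\infty$ with $C>0$, so we may take $\Phi$ to be real with $\Phi(z)/z$ tending to a negative number.
The rays of angles $0$ and $1/2$ then lie in the negative and positive real axes.
Every other ray lies in $\Hyp^+$ or in $\Hyp^-$.

\begin{lem}\label{lem:rays}
There are rays $R^+\subseteq\Hyp^+$ and $R^-\subseteq\Hyp^-$ with pre-periodic angles which land at $v$.
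\end{lem}
\begin{proof}
The domain $\Omega=\C-\big((-\infty,0]\cup[v,\infty)\big)$ is simply connected and contains no critical value.
Let $\rho_L$ and $\rho_R$ be the inverse branches of $g$ on $\Omega$ that map $(0,v)$ onto $(0,\omega)$ and $(\omega,1)$.
Their images lie in $Y$.
The branch $\rho_L$ preserves each half-plane, and $\rho_R$ maps each into the other.

The composition of either branch with $Q_s$ is the inverse branch of $h$ that maps $(0,v)$ onto $(s,2)$.
By Lemma \ref{lem:sheets}, it tends to $\infty$ at $\infty$.
Since $Q_s$ is a polynomial, so do $\rho_L$ and $\rho_R$.
Hence they send non-real rays to non-real rays.
On the interval of angles of either half-plane, they act by branches of division by $6$.

Let $y_m$ be periodic.
Let $\rho$ be the composition of the branches $\rho_L,\rho_R$ which follows its cycle backward twice.
Then $\rho$ maps $\Hyp^+$ into itself, and it extends holomorphically to a neighborhood of $y_m$, where it has an attracting fixed point.
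By Vitali's theorem, $\rho^n\to y_m$ locally uniformly on $\Hyp^+$.

The map $\rho$ acts as an affine contraction on the open interval $I$ of angles of rays in $\Hyp^+$.
So it has a fixed point $\theta\in\overline I$, which is periodic under multiplication by $6$.
If $\theta$ were an endpoint of $I$, it would be $0$, and rays contained in $Y$ would accumulate on the negative real axis.
This contradicts \eqref{eqn:Y}.
Thus the ray of angle $\theta$ lies in $\Hyp^+$ and is invariant under $\rho$.
It therefore lands at $y_m$.

Pull this ray back along $y_{m-1},\ldots,y_0$ using $\rho_L$ and $\rho_R$.
We obtain a non-real ray landing at $v$.
Its mirror image is the other ray.
\end{proof}

Let $\theta^\pm$ be the angles of $R^\pm$.
We write $\lambda=(\gamma,b)$ for a complex parameter near $\lambda_0=(\gamma_0,s(\gamma_0))$, and $G_\lambda$ for the potential of $f_\lambda$.
Let $y(\lambda)$ be the holomorphic continuation of $v$ as a pre-periodic point.
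The next lemma is the usual stability of rays (cf. \cite[Lemma B.1]{GM}).

\begin{lem}\label{lem:stab}
For $\lambda$ near $\lambda_0$ and $t\in[0,\infty]$, there are points $R^\pm_\lambda(t)\in\hat\C$, continuous in $(\lambda,t)$ and holomorphic in $\lambda$, such that
\begin{itemize}
\item $R^\pm_{\lambda_0}$ is the ray $R^\pm$ together with its endpoints;
\item $R^\pm_\lambda(0)=y(\lambda)$, $R^\pm_\lambda(\infty)=\infty$, and $G_\lambda(R^\pm_\lambda(t))=t$ for $t>0$;
\item $R^+_\lambda(t)\neq R^-_\lambda(t')$ for all $t\geq0$ and $0<t'<\infty$.
\end{itemize}
\end{lem}
\begin{proof}
The forward orbits of $R^\pm$ consist of finitely many rays, whose closures contain no finite critical point.
Near $\infty$, these rays move with the B\"ottcher coordinate.
Their parts above any given positive potential are obtained by finitely many pullbacks under local inverse branches, so they move holomorphically as well.
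Below a small potential, the periodic rays lie in small disks around the repelling cycle.
There the inverse branches are uniform contractions for $\lambda$ near $\lambda_0$, and iterating them extends the motion continuously down to potential $0$.
The strictly pre-periodic rays are obtained by finitely many further pullbacks.

Suppose that $R^+_\lambda(t)=R^-_\lambda(t')$ with $0<t'<\infty$.
Then $t=t'$, and applying $f_\lambda^n$ gives $6^n\theta^+=6^n\theta^-$ for large $n$.
So $g^n$ identifies the points of equal potential on $R^+$ and $R^-$.
This is impossible, since $g^n$ is injective near $v$.
\end{proof}

\subsection*{Splitting the critical value}
We now move $v_1$ and $v_2$ onto the two rays.
Let $p(\gamma)$ be the pole of $h_\gamma$ that continues $p$.

\begin{lem}\label{lem:split}
For all small $t>0$, there is a parameter $\lambda=\lambda_t=(\gamma,b)$, with $\lambda_t\to\lambda_0$ as $t\to0$, such that
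\begin{enumerate}
\item $v_1=R^+_\lambda(t)$ and $v_2=R^-_\lambda(t)$;
\item the arc $R^-_\lambda([t,\infty])$ has a lift under $h_\gamma$ joining $p(\gamma)$ to $b$;
\item the arc $R^+_\lambda([t,\infty])$ has a lift under $h_\gamma$ which starts at $p(\gamma)$ and contains no critical point of $h_\gamma$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $s$ is a simple critical point, there is a local coordinate $\zeta_\gamma$ at $s(\gamma)$, holomorphic in $\gamma$ and with image a fixed disk $\{|\zeta|<\epsilon\}$, such that
$$
h_\gamma(w)=v(\gamma)-\zeta_\gamma(w)^2.
$$
We use $(\gamma,\zeta)$, where $\zeta=\zeta_\gamma(b)$, as coordinates on a small polydisk $N$ around $\lambda_0$.
In these coordinates, $v_1=v(\gamma)$ and $v_2=v(\gamma)-\zeta^2$.

By Lemma \ref{lem:sheets}, the lift $\eta^-\circ R^-_{\lambda_0}$ runs from $p$ to $s$.
Choose $t_0>0$ so small that its part of potential at most $t_0$ lies in the domain of $\zeta_{\gamma_0}$.
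Decreasing $t_0$ and shrinking $N$, we may assume that
$$
|R^+_\lambda(t)-R^-_\lambda(t')|<\epsilon^2\qquad\text{for }\lambda\in N,\ t,t'\in[0,t_0].
$$
The lift of $R^-_{\lambda_0}([t_0,\infty])$ from $p$ contains no critical point.
So, after shrinking $N$ again, the lift of $R^-_\lambda([t_0,\infty])$ from $p(\gamma)$ depends continuously on $\lambda$ and ends in the domain of $\zeta_\gamma$.
Let $e(\lambda)$ be the coordinate of its endpoint.
Then
$$
e(\lambda)^2=v(\gamma)-R^-_\lambda(t_0)\neq0.
$$

By Lemma \ref{lem:stab}, $R^+_\lambda(t)-R^-_\lambda(t')$ does not vanish on the simply connected set $N\times[0,t_0]\times(0,t_0]$.
Let $\delta(\lambda,t,t')$ be its continuous square root with
$$
\delta(\lambda_0,0,t_0)=e(\lambda_0).
$$
It is holomorphic in $\lambda$.
For $0<t\leq t_0$, define $E_t:N\longrightarrow\C^2$ by
$$
E_t(\lambda)=\big(v(\gamma)-R^+_\lambda(t),\ \zeta-\delta(\lambda,t,t)\big).
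$$
As $t\to0$, these holomorphic maps converge locally uniformly to
$$
E_0(\lambda)=\big(v(\gamma)-y(\lambda),\ \zeta\big).
$$

We claim that $\lambda_0$ is an isolated zero of $E_0$.
Otherwise $v(\gamma)=y(\gamma,0)$ for all $\gamma$ near $\gamma_0$.
By analyticity, $\omega$ would then be pre-periodic under $g_\gamma$ for all $\gamma\in[1/4,1]$.
But $g_1(\omega)=1/2<\omega$ and $g_1$ is strictly increasing on $[0,\omega]$, so the orbit of $\omega$ under $g_1$ is strictly decreasing.
This proves the claim.

An isolated zero of a holomorphic map of $\C^2$ has positive local degree.
Hence $E_t$ has a zero $\lambda=\lambda_t$ for small $t$, with $\lambda_t\to\lambda_0$.
At this parameter,
$$
v_1=R^+_\lambda(t),\qquad v_2=v_1-\delta(\lambda,t,t)^2=R^-_\lambda(t),
$$
which is (1).

The numbers $\delta(\lambda,t,t_0)$ and $e(\lambda)$ now have the same square.
Both are close to $e(\lambda_0)\neq0$, so they are equal.
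Therefore the path
$$
t'\longmapsto\zeta_\gamma^{-1}\big(\delta(\lambda,t,t')\big),\qquad t'\in[t,t_0],
$$
continues the lift of $R^-_\lambda$ from $p(\gamma)$ down to potential $t$.
It ends at $\zeta_\gamma^{-1}(\zeta)=b$, which gives (2).

Finally, by Lemma \ref{lem:sheets}, the compact arc $\eta^+\circ R^+_{\lambda_0}([0,\infty])$ starts at $p$ and contains no critical point.
Lifting by local inverse branches along it gives (3) for $\lambda$ near $\lambda_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mis}]
Let $\lambda=\lambda_t$ be as in Lemma \ref{lem:split}, and let $\Gamma^\pm=R^\pm_\lambda([t,\infty])$.
These arcs contain $\infty$, and $G_\lambda\geq t$ on them.
So they lie in the component $\Delta$ of $\{G_\lambda>t/2\}$ containing $\infty$.
Thus condition (1) of Proposition \ref{prop:crit} holds, and $\Delta$ is a disk by Lemma \ref{lem:disk}.

The critical values of $h_\gamma$ in $\Delta$ are $v_1$ and $\infty$, the endpoints of $\Gamma^+$.
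By Lemma \ref{lem:split}(3), the inverse branch of $h_\gamma$ sending $\infty$ to $p(\gamma)$ extends to a neighborhood of $\Gamma^+$.
Loops in this neighborhood generate the fundamental group of $\Delta-\{v_1,\infty\}$, so the branch extends to all of $\Delta$.
Its image is a component of $h_\gamma^{-1}(\Delta)$ on which $h_\gamma$ is injective.
This component does not contain $\infty$, and it contains $b$ by Lemma \ref{lem:split}(2).

Thus condition (2) holds as well, and $f_{\lambda_t}\in\HC$.
Letting $t\to0$ gives $g\in\overline{\HC}$.
Since $\omega\in J(g)$, the map $g$ is not hyperbolic, so $g\in\partial\HC$.
\end{proof}

\section{Boundary of $\HC$}\label{sec:boundary}
In this section we pass from Misiurewicz maps to their limits.

\subsection*{Kneading sequences}
The {\em kneading sequence} of a unimodal map is the itinerary of its critical value.
We write $L$ for the increasing lap, $R$ for the decreasing lap and $C$ for the turning point.
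Call a sequence {\em admissible} if it is the kneading sequence of a real $P_c$ with connected Julia set.
We use the following known facts; see \cite{MT} and \cite[Chapter II]{dMvS} for the first three.

\begin{itemize}
\item[(K1)] A $C^1$-continuous path of unimodal maps whose kneading sequences at the two ends are $L^\infty$ and $RL^\infty$ realizes every admissible sequence \cite[\S 12]{MT}.
The only admissible sequences ending in $L^\infty$ are $L^\infty$ and $RL^\infty$.
\item[(K2)] A real $P_c$ with connected Julia set has a non-repelling cycle in $\C$ if and only if its kneading sequence is periodic.
If the sequence is strictly pre-periodic, then the critical orbit lands on a repelling cycle.
\item[(K3)] Every non-periodic admissible sequence is a limit of strictly pre-periodic admissible sequences different from $RL^\infty$.
\item[(K4)] A non-periodic admissible sequence is realized by only one real $c$.
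\end{itemize}

For (K3), an infinitely renormalizable sequence is a product $A_1*A_2*\cdots$, and it is the limit of the sequences $A_1*\cdots*A_k*RL^\infty$.
Any other non-periodic sequence is $A*\nu$, where $A$ may be empty and $\nu$ is the kneading sequence of a tent map of slope in $(\sqrt2,2]$.
The slopes with strictly pre-periodic turning point are dense in this interval.

For (K4), two such polynomials are topologically conjugate on $\R$.
By \cite{KSS} they are quasiconformally conjugate on $\C$, and by \cite{Shen} their Julia sets carry no invariant line field.
Hence they coincide.
We need (K4) only to identify the parameter $c$ in Theorem \ref{thm:main}.

\begin{lem}\label{lem:str}
Let $\gamma\in[1/4,1]$, and suppose that the orbit of $\omega$ under $g_\gamma$ does not converge to $0$.
Then $\gamma>1/4$, and the restriction in Lemma \ref{lem:pl} is hybrid equivalent to a real $P_c$ with connected Julia set and the same kneading sequence as $g_\gamma$.
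\end{lem}
\begin{proof}
We have $\gamma\neq1/4$, since $g_{1/4}$ sends $\omega\mapsto1\mapsto0$.
By Lemma \ref{lem:pl} and the straightening theorem \cite{DH85}, the restriction is hybrid equivalent to a quartic polynomial with one critical point and connected Julia set.
Performing the straightening symmetrically, we may take this polynomial to be a real $P_c$ and the conjugacy to preserve $\R$.
The conjugacy then matches increasing and decreasing laps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\nu$ be the kneading sequence of $P_c$.
It is not periodic by (K2).
Choose $\nu_k\to\nu$ as in (K3).
The kneading sequences of $g_1$ and $g_{1/4}$ are $L^\infty$ and $RL^\infty$.
So by (K1), there are $\gamma_k\in[1/4,1]$ such that $g_{\gamma_k}$ has kneading sequence $\nu_k$.

Since $\nu_k$ does not end in $L^\infty$, the orbit of $\omega$ under $g_{\gamma_k}$ does not converge to $0$.
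By Lemma \ref{lem:str} and (K2), it lands on a repelling cycle.
Proposition \ref{prop:mis} gives $g_{\gamma_k}\in\partial\HC$.
After passing to a subsequence, $\gamma_k\to\gamma$, and
$$
g:=g_\gamma\in\partial\HC.
$$

Convergence to an attracting cycle is an open condition.
So the orbit of $\omega$ under $g$ does not converge to an attracting cycle.
In particular, it does not converge to $0$, and $\omega$ is not periodic.
The latter implies that the kneading sequence is continuous at $\gamma$, so $g$ has kneading sequence $\nu$.
By Lemma \ref{lem:str} and (K4), $g$ has a polynomial-like restriction hybrid equivalent to $P_c$.

It remains to check the cycles of $g$.
An attracting or parabolic cycle other than $0$ and $\infty$ would attract the orbit of the critical value $v$.
It would then lie in the filled Julia set of the restriction and give a non-repelling cycle of $P_c$.
A Cremer point, or the boundary of a Siegel disk, lies in the closure of the post-critical set, and hence in $[0,1]$.
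This is impossible for a Cremer point, since a real cycle has a real multiplier.
It is impossible for a Siegel disk, which would then contain $\hat\C-[0,1]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:inf}]
Any infinite sequence of unimodal renormalization types determines a non-periodic admissible sequence, and hence a real $P_c$ as in Theorem \ref{thm:main}.
By the complex bounds of Levin and van Strien \cite{LvS}, its deep renormalizations extend to polynomial-like maps.
These can be restricted to arbitrarily small neighborhoods of their filled Julia sets.
The hybrid conjugacy then carries them to renormalizations of the map $g\in\partial\HC$.
\end{proof}

\section{Self-bumps on $\partial\HC$}\label{sec:sb}
In this section we prove Theorem \ref{thm:sb}.
Let $g=g_\gamma\in\partial\HC$ be the map constructed in \S\ref{sec:boundary}.
We distinguish two approaches to $g$ by recording which of its poles are absorbed by the immediate basin.

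The map $g$ has a pole of order $6$ at $\infty$ and six simple finite poles.
Let $\Pi$ be the set of finite poles.
None of them is real, since $r_\gamma>0$ on $\R$.
So complex conjugation acts on $\Pi$ without fixed points.

Choose a small disk $B$ around $\infty$ and a small neighborhood $N_0$ of $g$ with the following properties.
Each $f\in N_0$ maps $\overline B$ into $B$, so $B$ lies in the immediate basin $U_f$ of an attracting fixed point $a_f$.
The point $a_f$ has six preimages in $B$, counted with multiplicity.
Its other six preimages $z_\pi(f)$, $\pi\in\Pi$, are simple, lie near the points of $\Pi$, and depend continuously on $f$.
Define
$$
S(f)=\{\pi\in\Pi:z_\pi(f)\in U_f\}.
$$

\begin{lem}\label{lem:S}
The set $S(f)$ has three elements for every $f\in N_0\cap\HC$, and it is locally constant on $N_0\cap\HC$.
\end{lem}
\begin{proof}
The two immediate basins of $f_*$ are mapped to themselves with degrees $2$ and $9$, and these degrees are constant on $\HC$ \cite{Mil12}.
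The degree of $f$ on $U_f$ is $6+\#S(f)$.
So it equals $9$, and $\#S(f)=3$.

If $z_\pi(f)\in U_f$, it is joined to $a_f$ by a compact path in the basin, and this persists under perturbation.
Hence $S(f')\supseteq S(f)$ for $f'$ near $f$.
Equality follows for $f'\in\HC$, since both sets have three elements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sb}]
Let $\overline f(z)=\overline{f(\overline z)}$.
The involution $f\mapsto\overline f$ fixes $g$.
It also fixes $f_*$, so it preserves $\HC$.

Let $N\subseteq N_0$ be a neighborhood of $g$.
Choose $f\in\HC$ so close to $g$ that both $f$ and $\overline f$ lie in $N$.
Then $S(\overline f)$ is the complex conjugate of $S(f)$.
A set of three elements cannot be invariant under an involution without fixed points, so $S(\overline f)\neq S(f)$.
By Lemma \ref{lem:S}, $N\cap\HC$ is disconnected.
\end{proof}

\end{document}
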